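\documentclass[11pt]{amsart}

\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage[a4paper, hmargin=2cm, vmargin={3cm, 3cm}]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\def\eps{{\varepsilon}}
\def\La{{\Lambda}}
\def\la{{\lambda}}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\SL}{\operatorname{SL}}

\begin{document}

\title[Explicit points on the sphere]{Explicit points on the sphere with small cap discrepancy}
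\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1984, Beck showed that the least spherical cap discrepancy of $N$ points on the two-dimensional sphere is $N^{-3/4+o(1)}$. His configurations are random, and the best published bound for an explicit configuration has order $N^{-1/2}$. We give a closed formula for configurations with discrepancy at most $N^{-11/16+o(1)}$. They are obtained from the integer lattice by two shears and an equal-area projection. The same bound holds with caps replaced by semialgebraic sets of bounded complexity.
\end{abstract}

\maketitle

\section{Introduction}
The \emph{spherical cap discrepancy} measures how evenly a finite configuration is spread over the unit sphere $\bS^2\subset\bR^3$. For a list $\mathcal P$ of $N$ points it is given by
\[
D(\mathcal P)=\sup_{\mathcal C}\Big|\frac{\#(\mathcal P\cap \mathcal C)}{N}-\frac{\operatorname{Area}(\mathcal C)}{4\pi}\Big|\, ,
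\]
where $\mathcal C$ runs over all intersections of $\bS^2$ with a half-space. Beck~\cite{Bec84a,Bec84b} proved that
\begin{equation}\label{eq:beck}
cN^{-3/4}\le \inf_{\mathcal P} D(\mathcal P)\le CN^{-3/4}\sqrt{\log N}\, .
\end{equation}
For the upper bound, he placed one random point in each cell of an equal-area partition of the sphere.

\subsection{Explicit configurations}
It is a long-standing problem to write down configurations which come close to~\eqref{eq:beck}, see e.g.~\cite{ABD12,Eta21}. General derandomization methods~\cite{Cha00} will find such configurations by examining a net of all caps. What is sought is a formula, which gives each point directly from its label and involves no search.

Lubotzky, Phillips and Sarnak~\cite{LPS86} obtained $N^{-1/3}(\log N)^{2/3}$ using Hecke operators. Aistleitner, Brauchart and Dick~\cite{ABD12} proved the bound $\mathcal O(N^{-1/2})$ for spherical Fibonacci lattices and spherical digital nets. The order is exactly $N^{-1/2}$ for the Diamond ensemble~\cite{Eta21} and for the HEALPix points~\cite{FHM23}. This is also the order for independent uniform points, and we know of no better published bound for an explicit family.

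The argument in~\cite{ABD12} goes through the discrepancy of a planar configuration with respect to all convex sets. By a theorem of Schmidt~\cite{Sch75}, the latter is never below $cN^{-2/3}$, so convexity alone cannot lead past the exponent $2/3$. Our main result passes this exponent.

\subsection{The sheared lattice}
Given a large real number $R$, put
\[
\ell=R^{5/8},\qquad b=2+\big\lfloor\sqrt{\log\log R}\,\big\rfloor,\qquad m=\big\lceil\log_b(3R^{3/8})\big\rceil,\qquad J=b^m .
\]
For $\nu\in\{1,2\}$ and $i\ge1$, the base $b$ digits of $i$ define a map of $\{0,\ldots,b-1\}$ to itself,
\[
\tau^{\nu}_i(u)=\big\lfloor i/b^{\,u+(\nu-1)b}\big\rfloor \bmod b\, .
\]
If $j\equiv\sum_{i=1}^m j_ib^{m-i}\pmod J$ with digits $0\le j_i<b$, we set
\[
t^{\nu}_j=\sum_{i=1}^m\tau^\nu_i(j_i)\,b^{-i}\in[0,1)\, .
\]
Writing $\{\cdot\}$ for the fractional part and $\|\cdot\|$ for the distance to $\bZ$, we define continuous functions
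\begin{equation}\label{eq:def_G}
G_\nu(x)=R^{3/8}\,t^\nu_{\lfloor x/\ell\rfloor}\,\|x/\ell\|+\{x/\ell\}^3-\{x/\ell\}\, ,
\end{equation}
and an area-preserving homeomorphism of the plane
\begin{equation}\label{eq:def_Psi}
\Psi(x,y)=(X,Y),\qquad Y=y+G_1(x),\qquad X=x-G_2(Y)\, .
\end{equation}
The \emph{sheared lattice} is the set $\Psi(\bZ^2)$. Once the parameters are known, each of its points is computed from its label in $\mathcal O(\log R)$ arithmetic operations.

To pass to the sphere we use Lambert's area-preserving map
\[
\Pi(u)=\Big(u\sqrt{1-|u|^2/4},\ 1-|u|^2/2\Big),\qquad u\in\bR^2,\quad |u|<2\, .
\]
Given $N$, take $R=2\sqrt{N/\pi}$ and $p_0=(3R/2,3R/2)$, and list the points
\[
\Pi\big(4(p-p_0)/R\big),\qquad p\in\Psi(\bZ^2),\quad |p-p_0|<R/2\, ,
\]
in the lexicographic order of their labels. We will see that there are $N+\mathcal O(N^{5/16+\eps})$ of them. Let $\mathcal P_N$ be this list, truncated or padded with arbitrary points to length exactly $N$.

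\begin{theorem}\label{thm:sphere}
For every $\eps>0$ and all $N\ge N_0(\eps)$, we have
\[
D(\mathcal P_N)\le N^{-11/16+\eps}\, .
\]
\end{theorem}

We deduce this from a planar statement. A set is \emph{semialgebraic of complexity at most $D$} if it is a Boolean combination of at most $D$ sets $\{P\ge0\}$, where each $P$ is a polynomial of degree at most $D$.

\begin{theorem}\label{thm:plane}
Let $D\ge1$, $\eps>0$ and $R\ge R_0(D,\eps)$. Every semialgebraic set $E\subset[R,2R]^2$ of complexity at most $D$ satisfies
\[
\big|\#\big(\Psi(\bZ^2)\cap E\big)-\operatorname{Area}(E)\big|\le R^{5/8+\eps}\, .
\]
\end{theorem}

\begin{remark*}
Theorem~\ref{thm:sphere} covers three quarters of the gap between the exponents $1/2$ and $3/4$. It does not reach Beck's exponent, and an explicit configuration attaining $3/4$ remains to be found. The result is asymptotic: since $b$ grows slowly, our $N_0(\eps)$ is very large.
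\end{remark*}

\subsection{Related works}
Several random configurations besides Beck's attain the upper bound in~\eqref{eq:beck} up to logarithms. Alishahi and Zamani~\cite{AZ15} treated the spherical ensemble, and determinantal processes on other homogeneous spaces are studied in~\cite{BEGLM26}.

For the lattice $\bZ^2$ and a disk of radius $R$, the counting problem in Theorem~\ref{thm:plane} is the Gauss circle problem. Iwaniec and Mozzochi~\cite{IM88} obtained the exponent $7/11$ by adapting the method of Bombieri and Iwaniec~\cite{BI86}, and Huxley~\cite{Hux03} reached $131/208$. Bourgain~\cite{Bou17} brought decoupling into this method. It was applied to the circle problem by Li and Yang~\cite{LY23}, and recently Cen, Gao, Zhang and Zhang~\cite{CGZZ26} went below $5/8$. We claim no new bound for the circle problem. These results rest on the curvature of the boundary, and they do not extend to the sets in Theorem~\ref{thm:plane}: for $\bZ^2$, a rectangle may have error of order $R$, and one inflection point may cost $R^{2/3}$. Inflections cannot be avoided on the sphere, because every smooth row of points has osculating circles.

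Section~\ref{sec:long} follows the plan of~\cite{BI86,IM88}, and Lemma~\ref{lemma:close} is a version of their second spacing estimate. We state the accompanying mean value estimate on the space of affine lattices, a setting in which Elkies and McMullen~\cite{EM04} studied lattice points near a parabola. Its proof uses the decoupling theorem of Bourgain, Demeter and Guth~\cite{BDG16}, together with the device of slicing a cone radially, as in Pramanik and Seeger~\cite{PS07}. The sequences $t^\nu_j$ imitate random Cantor sets, whose intersections with families of curves were studied by Shmerkin and Suomala~\cite{SS18}. We replace randomness by running through all digit tables in turn, in the spirit of Champernowne's normal number.

\subsection{Structure of the proof}
We have to count the points of $\bZ^2$ in $\Psi^{-1}(E)$. We cut the boundary of $E$ into arcs on which the curvature has a fixed order of magnitude, and treat these arcs in separate regimes.
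\begin{itemize}
\item Section~\ref{sec:prelim} expresses the error along an arc by oscillatory integrals;
\item Section~\ref{sec:slopes} shows that the shears spread out the slopes of the boundary;
\item Section~\ref{sec:short} bounds the error along flat arcs and short curved arcs;
\item Section~\ref{sec:long} bounds the error along long curved arcs;
\item Section~\ref{sec:conclusion} combines these bounds and proves both theorems;
\item Appendix~\ref{sec:moment} proves the mean value estimate used in Section~\ref{sec:long}.
\end{itemize}

The exponent $5/8$ comes about as follows. On an arc with radius of curvature $R$, a point with rational slope $p/q$ contributes about $R^{1/2}q^{-3/2}$ to the error. Adding absolute values over $q\le R^{1/4}$ gives $R^{5/8}$, and the denominators $q>R^{3/8}$ can be smoothed away at the same price. For the denominators in between, we cut the arc into blocks of length $\sqrt R$ and find cancellation inside most blocks. We never use cancellation between different blocks, so the estimate survives when the arc is broken up and its parts are slightly tilted.

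We use this freedom to deal with arcs of small curvature, which could follow one rational direction for too long. The first term in~\eqref{eq:def_G} breaks every arc into segments of length at most about $\ell=R^{5/8}$, and tilts them so that only $R^{o(1)}$ of them share a slope. The cubic term in~\eqref{eq:def_G} prevents these segments from being straight.

\subsubsection*{Policy on constants}
We write $A\lesssim B$ or $A=\mathcal O(B)$ if $|A|\le CB$, and $A\asymp B$ if also $B\lesssim A$. Constants may depend on $D$ and $\eps$, and never on $R$ or on the set $E$. The letter $\eps$ denotes an arbitrarily small positive number, and we absorb bounded multiples of $\eps$ into $\eps$. We always assume that $R$ is large.

\section{Preliminaries}\label{sec:prelim}
The following notation is in force for the rest of the paper.
\begin{itemize}
\item $\ell=R^{5/8}$, $H=R^{3/8}$ and $\Delta=R^{-1/4}$;\item $e(u)=e^{2\pi iu}$ and $\psi(u)=\{u\}-\frac12$;
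\item $\varphi\ge0$ is a fixed smooth even function with integral $1$, supported in $[-1,1]$;
\item for a real function $F$ on a bounded interval $I$, its \emph{rounding error} is
\[
\cE(F,I)=\sup_{x_0,y_0\in\bR}\Big|\sum_{x\in I\cap(x_0+\bZ)}\psi\big(F(x)+y_0\big)\Big|\, ;
\]
\item the \emph{slope range} of $F$ is the interval $F'(I)$.
\end{itemize}
The rounding error is at most $|I|+1$, is subadditive under partitions of $I$, and is unchanged if $F$ is replaced by $-F$. The graph of $F$ contains at most $2\cE(F,I)$ lattice points, because $\psi$ has unit jumps. Since $\psi(u')-\psi(u)\le u'-u$ for $u'\ge u$, we also have
\begin{equation}\label{eq:perturb}
\cE(F,I)\le\cE(Q,I)+2(|I|+1)\sup_I|F-Q|\, .
\end{equation}

\subsection{From lattice points to oscillatory integrals}
\begin{claim}\label{claim:green}
Let $U$ be a Jordan domain whose boundary is a concatenation of finitely many $C^2$ graphs $y=F(x)$ or $x=F(y)$, over intervals $I$, with $|F'|\le2$. Then
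\[
\big|\#(U\cap\bZ^2)-\operatorname{Area}(U)\big|\lesssim\sum_{(F,I)}\Big(\cE(F,I)+1+\int_I|F''|\Big)\, .
\]
\end{claim}
\begin{proof}
A small generic translation changes the count by at most the number of lattice points on the boundary. So we may assume that there are none, and that no endpoint of a graph has an integer coordinate. The distribution $1-\psi'$ is the counting measure on $\bZ$, and the form
\[
\alpha=\psi(y)\big(1-\psi'(x)\big)\,dx-\psi(x)\,dy
\]
has $d\alpha=\big[(1-\psi'(x))(1-\psi'(y))-1\big]\,dx\wedge dy$. Applying Green's theorem to a mollification of $\psi$ and passing to the limit, we see that the error equals $\int_{\partial U}\alpha$. A graph $y=F(x)$ contributes $\pm\big(\sum_{x\in I\cap\bZ}\psi(F(x))-\int_I\psi F'\big)$, and the integral is $\mathcal O(1+\int_I|F''|)$ by parts. For a graph $x=F(y)$, argue in the same way with
\[
\alpha+d\big(\psi(x)\psi(y)\big)=\psi(y)\,dx-\psi(x)\big(1-\psi'(y)\big)\,dy\, .\qedhere
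\]
\end{proof}

For integers $a$ and $h\ge1$, put
\[
\cI_F(a,h)=\frac{\widehat\varphi(h/H)}{h}\int_Ie\big(hF(x)-ax\big)\,dx\qquad\text{if }\operatorname{dist}\big(a,hF'(I)\big)<\tfrac12\, ,
\]
and put $\cI_F(a,h)=0$ otherwise.

\begin{claim}\label{claim:fourier}
Suppose that $|I|\lesssim R$, and that $F'$ is continuous and monotone with $|F'|\lesssim1$. After a suitable translation of the graph of $F$,
\[
\cE(F,I)\lesssim\frac{|I|}{H}+\log^2R+\Big|\sum_{a,h}\cI_F(a,h)\Big|\, .
\]
\end{claim}
\begin{proof}
Translate the graph so that $x_0=y_0=0$ nearly attains the supremum. The smoothed function
\[
\psi_H(u)=\int\psi(u-s/H)\varphi(s)\,ds=-\sum_{h\ne0}\frac{\widehat\varphi(h/H)}{2\pi ih}\,e(hu)
\]
satisfies $\psi_H(u+1/H)-2/H\le\psi(u)\le\psi_H(u-1/H)+2/H$. Thus, after a further vertical translation by $\pm1/H$, it is enough to bound $\sum_x\psi_H(F(x))$. By the truncated Poisson formula~\cite[Lemma~4.7]{Tit86}, the sum $\sum_xe(hF(x))$ equals the sum of the integrals above, up to $\mathcal O(\log(2+h))$. Summing over $h$ gives the claim.
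\end{proof}

The terms with $h>HR^\eps$ are negligible, by the decay of $\widehat\varphi$. We will always write
\[
(a,h)=k\,(p,q),\qquad k,q\ge1,\qquad \gcd(p,q)=1\, .
\]

\subsection{Small denominators}
The following estimate uses no cancellation between frequencies.

\begin{lemma}\label{lemma:absolute}
Consider a finite family of graphs as in Claim~\ref{claim:fourier}, whose slope ranges lie in one interval of length $w\lesssim1$. Let $R^{-1}\le v\lesssim1$ and $\gamma\in\{\frac13,\frac12\}$. Suppose that every interval of length $v$ meets $\mathcal O(R^\eps)$ of the slope ranges, and that $|\int_Ie(hF(x)-ax)\,dx|\lesssim Mh^{-\gamma}$ for all $a,h$ and all graphs. Then for $1\le\la\le R$,
\[
\sum_F\ \sum_{a,h:\ q\le\la}|\cI_F(a,h)|\lesssim R^\eps\big(M+Mw\la^{1-\gamma}+v^{-1}\big)\, .
\]
\end{lemma}
\begin{proof}
Fix $(a,h)$. For each $j\ge0$, there are $\mathcal O(R^\eps)$ slope ranges at distance between $jv$ and $(j+1)v$ from $a/h$. For $j\ge1$, the first derivative test bounds the corresponding integrals by $\mathcal O(1/(hjv))$. Hence
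\[
\sum_F|\cI_F(a,h)|\lesssim R^\eps\big(Mh^{-1-\gamma}+v^{-1}h^{-2}\big)\, .
\]
For given $k$ and $q$, only $\mathcal O(1+wq)$ values of $p$ contribute. It remains to sum over $k\ge1$ and $q\le\la$.
\end{proof}

\section{Spreading the slopes}\label{sec:slopes}

\subsection{A recursion down the tree}
The next lemma contains everything we need to know about the sequences $t^\nu_j$.

\begin{lemma}\label{lemma:tree}
Let $(t_j,t'_j)$ stand for either $(t^1_j,t^2_j)$ or $(t^2_j,t^1_j)$, and fix $C\ge1$. Let $\phi$ and $A$ be monotone $C^1$ functions with monotone derivatives on an interval $I\subset[0,1]$, with $|\phi'|\le1$. Let $\Phi\in C^2([0,1]^2)$ have $|\partial_1\Phi|\ge\frac12$, and first and second derivatives bounded by $C$. Then there are $\mathcal O_{C,\eps}(R^\eps)$ pairs $0\le j,j'<J$ for which some $s\in I$ satisfies
\[
|s-j/J|\le C/J,\qquad|\phi(s)-j'/J|\le C/J,\qquad|A(s)-\Phi(t_j,t'_{j'})|\le C/J\, .
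\]
\end{lemma}

Note that no bound on $A'$ is assumed. We first look at a single level of the tree. For a constant $C_2$ and two maps $\tau,\tau'$ of $\{0,\ldots,b-1\}$ to itself, let $\Omega(\tau,\tau')\ge1$ be the largest possible number of pairs of digits $(u,u')$ with
\begin{equation}\label{eq:one_level}
\big|c_1\big(\tau(u)+c_2\tau'(u')\big)-c_3u-c_4\big|\le C_2,\qquad|u'-c_5u-c_6|\le C_2\, ,
\end{equation}
over all real parameters such that $\max(|c_1|,|c_3|)=1$, $|c_2|\le C_2$ and $|c_5|\le1$.

\begin{claim}\label{claim:tables}
The average of $\Omega(\tau,\tau')$ over all pairs of maps is $\mathcal O_{C_2}(\log b)$.
\end{claim}
\begin{proof}
If there is a solution then $|c_4|,|c_6|\lesssim b$. At the cost of enlarging $C_2$, we may round the parameters to multiples of $1/b$, which leaves $b^{\mathcal O(1)}$ systems. Fix one of them, fix $\tau'$, and choose $\tau$ uniformly at random.

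Each $u$ allows $\mathcal O(1)$ values of $u'$. The events that $u$ occurs in a solution are independent for different $u$, and each has probability $\mathcal O(1/(1+b|c_1|))$. Only $\mathcal O(1+b|c_1|)$ values of $u$ can occur at all. This is trivial if $|c_1|=1$, and follows from the first inequality in~\eqref{eq:one_level} if $|c_3|=1$. So the probabilities add up to $\mathcal O(1)$, and $k$ or more values of $u$ occur with probability at most $C^k/k!$. Take $k$ to be a large multiple of $\log b$, and use a union bound together with $\Omega\le b^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:tree}]
A \emph{node} of level $i$ is a choice of the first $i$ digits of both $j$ and $j'$. It determines the $i$-digit truncations $x,y,t,t'$ of the numbers $j/J,\,j'/J,\,t_j,\,t'_{j'}$. A \emph{witness} for the node is a point $s\in I$ such that
\[
|s-x|,\quad|\phi(s)-y|,\quad|A(s)-\Phi(t,t')|\ \le\ C_1b^{-i}\, .
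\]
We take $C_1\ge C$ so large that a witness for a node is also a witness for its parent. Let $N_i$ be the number of nodes of level $i$ which have a witness. We have to bound $N_m$.

By monotonicity, the witnesses of a node form an interval. Call the node \emph{bent} if $\phi'$ or $\arctan A'$ varies by more than $1/b$ on this interval. Both functions have bounded total variation, and each $s$ is a witness for $\mathcal O(1)$ nodes of a given level. Hence every level has $\mathcal O(b)$ bent nodes.

Consider a node of level $i\ge1$ which has a witness and is not bent. Over its interval of witnesses, the graphs of $\phi$ and $A$ have length $\mathcal O(b^{-i})$, so each stays within distance $\mathcal O(b^{-i-1})$ of a tangent line. At the child with new digits $(u,u')$, the value of $\Phi$ is
\[
\Phi(t,t')+b^{-i-1}\big(\partial_1\Phi(t,t')\,\tau(u)+\partial_2\Phi(t,t')\,\tau'(u')\big)+\mathcal O(b^{-i-1})\, ,
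\]
where $\tau,\tau'$ are the maps of level $i+1$. Insert this in the equations of the two tangent lines, multiply by $b^{i+1}$, and use $|\partial_1\Phi|\asymp1$. We find that the children which have a witness all solve one system~\eqref{eq:one_level}, with $C_2=C_2(C)$. Writing $\Omega_i$ for the value of $\Omega$ at level $i$, we obtain
\[
N_{i+1}\le\Omega_{i+1}N_i+\mathcal O(b^3),\qquad\text{and so}\qquad N_m\lesssim mb^3\prod_{i=1}^m\Omega_i\, .
\]
In any $b^{2b}$ consecutive levels, every pair of maps appears exactly once. By Claim~\ref{claim:tables} and the inequality of arithmetic and geometric means, the product is at most $(C\log b)^m\,(b^2)^{b^{2b}}$. This is $R^{o(1)}$, because $b\to\infty$ and $b^{2b}\log b=o(\log R)$.
\end{proof}

\subsection{Pulling back an arc}
Let $C_0$ be a large absolute constant.

\begin{definition}\label{def:arcs}
A \emph{simple arc} is a graph $Y=f(X)$ or $X=f(Y)$ contained in $[R,2R]^2$, where $f\in C^3$, $|f'|\le1$, and $f,f',f'',f'''$ are monotone. Its \emph{length} $L$ is the length of the domain of $f$. The arc is \emph{flat} if
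\[
|f''|\le C_0\ell^{-2}\qquad\text{and}\qquad|f'''|\le\ell^{-3}\, .
\]
For $\ell\le\rho\le\ell^2/C_0$, it is \emph{$\rho$-curved} if
\[
1/\rho\le|f''|\le2/\rho\qquad\text{and}\qquad|f'''|\le2/(\rho L)\, .
\]
\end{definition}

Observe that $L\le R$, and that $L\le2\rho$ for a $\rho$-curved arc. Between consecutive multiples of $\ell/2$, the function $G_\nu$ is a cubic polynomial with
\begin{equation}\label{eq:G_bounds}
G_\nu=\mathcal O(R^{3/8}),\qquad G_\nu'=\pm\Delta t^\nu_j+\mathcal O(\ell^{-1}),\qquad G_\nu''=\mathcal O(\ell^{-2}),\qquad G_\nu'''=6\ell^{-3}\, ,
\end{equation}
where $j=\lfloor x/\ell\rfloor$. We cut a simple arc into \emph{segments}, on each of which both variables $x$ and $Y$ in~\eqref{eq:def_Psi} stay between consecutive multiples of $\ell/2$. Each segment has length $\mathcal O(\ell)$. We need only $\mathcal O(1)$ segments for each pair of indices $(\lfloor x/\ell\rfloor,\lfloor Y/\ell\rfloor)$, and so $\mathcal O(1+L/\ell)$ in all. Indeed, if $Y=f(X)$ then $x$ and $Y$ are monotone along the arc. If $X=f(Y)$, then $x=f(Y)+G_2(Y)$ has a monotone third derivative between consecutive multiples of $\ell/2$, and so has at most four intervals of monotonicity there.

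The preimage of a segment under $\Psi$ is a graph. If $Y=f(X)$, it is $y=F(x)$ with
\begin{equation}\label{eq:case1}
F'=\frac{f'}{1+G_2'f'}-G_1'\, ,\qquad F''=\frac{f''-G_2''f'^3}{(1+G_2'f')^3}-G_1''\, .
\end{equation}
If $X=f(Y)$, it is $x=F(y)$ with
\begin{equation}\label{eq:case2}
F'=\frac{g}{1-G_1'g}\, ,\qquad F''=\frac{f''+G_2''+G_1''g^3}{(1-G_1'g)^3}\, ,\qquad g=f'+G_2'\, .
\end{equation}
Differentiating once more and using~\eqref{eq:G_bounds}, we get in both cases
\begin{equation}\label{eq:F_bounds}
\begin{gathered}
F'=f'+\mathcal O(\Delta),\qquad F''=\big(1+\mathcal O(\Delta)\big)f''+\mathcal O(\ell^{-2}),\\
F'''=\big(1+\mathcal O(\Delta)\big)f'''\mp6(1+f'^4)\ell^{-3}+\mathcal O\big(\Delta\ell^{-3}+\ell^{-2}|f''|+\Delta|f''|^2\big)\, ,
\end{gathered}
\end{equation}
with the upper sign for~\eqref{eq:case1} and the lower sign for~\eqref{eq:case2}. In particular,
\begin{equation}\label{eq:nondegenerate}
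|F'''|\asymp\ell^{-3}\ \text{ on flat arcs},\qquad F''/f''\asymp1\ \text{ on $\rho$-curved arcs}.
\end{equation}
For a simple arc $\Gamma$, we denote by $\cE(\Gamma)$ the sum of $\cE(F,I)$ over its segments. The slope range of a segment will always mean that of $F$.

\begin{lemma}\label{lemma:slopes}
Let $v=1/\ell$ for a flat arc and $v=\ell/\rho$ for a $\rho$-curved arc. Every interval of length $v$ meets the slope ranges of $\mathcal O(R^\eps)$ segments of the arc.
\end{lemma}
\begin{proof}
We may fix the two signs in~\eqref{eq:G_bounds}. For an arc $Y=f(X)$ let $(j,j')=(\lfloor x/\ell\rfloor,\lfloor Y/\ell\rfloor)$ and $(t,t')=(t^1_j,t^2_{j'})$. For an arc $X=f(Y)$ let $(j,j')=(\lfloor Y/\ell\rfloor,\lfloor x/\ell\rfloor)$ and $(t,t')=(t^2_j,t^1_{j'})$.

Fix $\sigma=\mathcal O(1)$. In~\eqref{eq:case1} or~\eqref{eq:case2}, replace $G_1',G_2'$ by their main terms and solve the equation $F'=\sigma$ for $f'$. The solutions are, respectively,
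\[
\frac{\sigma\pm\Delta t}{1\pm\Delta t'(\sigma\pm\Delta t)}\qquad\text{and}\qquad\frac{\sigma}{1\pm\Delta t'\sigma}\pm\Delta t\, .
\]
Each has the form $\sigma+\Delta\Phi_\sigma(t,t')$, where $\Phi_\sigma$ is bounded in $C^2$ and $|\partial_1\Phi_\sigma|=1+\mathcal O(\Delta)$. Apply Lemma~\ref{lemma:tree} with
\[
\phi(s)=\frac{f(J\ell s)}{J\ell}\, ,\qquad A(s)=\frac{f'(J\ell s)-\sigma}{\Delta}\, .
\]
It shows that only $\mathcal O(R^\eps)$ segments lie within distance $\mathcal O(\ell)$ of a point of the arc at which
\begin{equation}\label{eq:hit}
f'=\sigma+\Delta\Phi_\sigma(t,t')+\mathcal O(\Delta/J)\, ,
\end{equation}
with $(t,t')$ the values belonging to the segment.

Now suppose that $|F'-\sigma|\le v$ somewhere on a segment. At this point~\eqref{eq:hit} holds with the larger error $\mathcal O(v)$, as $v\ge1/\ell$. On a flat arc we have $v\le3b\Delta/J$, so~\eqref{eq:hit} holds once $\sigma$ is replaced by one of $\mathcal O(b)$ fixed numbers. On a $\rho$-curved arc we can remove the error by moving a distance $\mathcal O(\ell)$ along the arc, except for $\mathcal O(1)$ segments near its ends. The lemma follows.
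\end{proof}

\section{Upper bound for flat arcs and short curved arcs}\label{sec:short}
A $\rho$-curved arc is \emph{short} if $L\le R^{7/16}\sqrt\rho$, and \emph{long} otherwise.

\begin{proposition}\label{prop:short}
If $\Gamma$ is flat, or $\rho$-curved and short, then $\cE(\Gamma)\lesssim R^{5/8+\eps}$.
\end{proposition}
\begin{proof}
By~\eqref{eq:nondegenerate}, $F'$ is monotone on each segment, after cutting it in two if necessary. We apply Claim~\ref{claim:fourier}. Its first two terms add up to $\mathcal O(R/H+R^{3/8}\log^2R)$, which is acceptable. We bound the third by Lemma~\ref{lemma:absolute} with $\la=HR^\eps$ and with $v$ from Lemma~\ref{lemma:slopes}. Note that $v^{-1}\le\ell$.

On a flat arc, $f'$ varies by $\mathcal O(R\ell^{-2})=\mathcal O(\Delta)$, so we may take $w\lesssim\Delta$. The third derivative test~\cite[Ch.~VIII]{Ste93} gives $M=\ell$ and $\gamma=\frac13$. The resulting bound is
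\[
R^\eps\big(\ell+\ell\Delta H^{2/3}\big)\lesssim R^{5/8+\eps}\, .
\]
On a $\rho$-curved arc we may take $w\lesssim L/\rho+\Delta$, and the second derivative test gives $M=\sqrt\rho\le\ell$ and $\gamma=\frac12$. If the arc is short, the resulting bound is
\[
R^\eps\big(\ell+(L\rho^{-1/2}+\ell\Delta)H^{1/2}\big)\lesssim R^{5/8+\eps}\, .\qedhere
\]
\end{proof}

\section{Upper bound for long curved arcs}\label{sec:long}
\begin{proposition}\label{prop:long}
If $\Gamma$ is $\rho$-curved and long, then $\cE(\Gamma)\lesssim R^{5/8+\eps}$.
\end{proposition}

Here we need cancellation between frequencies, and it will come from an average over lattices. Let $\cL_n$ be the space of lattices in $\bR^2$ of covolume $1/n$, with its $\SL_2(\bR)$-invariant probability measure. Fix a constant $C_3$ and a smooth function $\omega$ with compact support in $(0,\infty)$. For $T\ge2$, $\La\in\cL_n$, $z\in\bR^2$ and an interval $V$, put
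\begin{equation}\label{eq:def_S}
S_V(\La,z)=\sum_{\substack{(\xi,\eta)\in\La\text{ primitive}\\ \xi/\eta\in V}}\omega(\eta)\,e\Big(T\frac{\xi^2}{\eta}+z\cdot(\xi,\eta)\Big),\qquad\cM(\La)=\sup_{z}\ \sup_{V\subset[-C_3,C_3]}|S_V(\La,z)|\, .
\end{equation}

\begin{proposition}\label{prop:moment}
If $1\lesssim n\lesssim T^2$, then
\[
\|\cM\|_{L^{12}(\cL_n)}\lesssim T^\eps n^{7/12}\big(1+n^2/T\big)^{1/6}\, .
\]
\end{proposition}

The proof does not involve the sheared lattice, and we postpone it to Appendix~\ref{sec:moment}.

\subsection{Parabolic blocks}
Fix a long $\rho$-curved arc. Since $R^{7/16}\sqrt\rho<L\le\min(R,2\rho)$, we have $R^{7/8}\lesssim\rho\le R^{9/8}$. Put
\[
\mu=\frac\rho R,\qquad w=\frac L\rho,\qquad\theta=\frac{\sqrt R}{\rho},\qquad\la_0=\frac{R^{1/4}}{w^2\mu}\, ,
\]
so that
\begin{equation}\label{eq:ranges}
R^{-1/8}\le w\le2,\qquad w\mu\le1,\qquad\theta\lesssim\Delta,\qquad R^{1/4}\lesssim\la_0\le H\, .
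\end{equation}
Cut the domain of each $F$ into \emph{blocks} of length $\sqrt R$ and at most one shorter block. This gives intervals $I_1,\ldots,I_B$, with
\[
B\lesssim L/\sqrt R=w/\theta=\sqrt R\,w\mu\, .
\]
Let $Q_r$ be the quadratic Taylor polynomial of $F$ at the left endpoint of $I_r$. By~\eqref{eq:F_bounds} we have $|F'''|\lesssim\ell^{-3}+1/(\rho L)$, so~\eqref{eq:perturb} yields
\begin{equation}\label{eq:to_blocks}
\cE(\Gamma)\le\sum_r\cE(Q_r,I_r)+\mathcal O\Big(LR^{3/2}\Big(\frac1{\ell^{3}}+\frac1{\rho L}\Big)\Big)=\sum_r\cE(Q_r,I_r)+\mathcal O(R^{5/8})\, .
\end{equation}
Let $\sigma_r$ be the slope of $Q_r$ at the left endpoint, and let $\kappa_r=Q_r''$. Changing all signs if necessary, we assume that $\kappa_r\asymp1/\rho$ is positive. The slope range of $Q_r$ has length $\mathcal O(\theta)$.

\begin{claim}\label{claim:blocks}
The slopes $\sigma_r$ are bounded and lie in an interval of length $\mathcal O(w)$. Every interval of length $\theta$ contains $\sigma_r$ for $\mathcal O(R^\eps)$ indices $r$. Moreover,
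\begin{equation}\label{eq:lipschitz}
|\log\kappa_r-\log\kappa_{r'}|\lesssim\frac{|\sigma_r-\sigma_{r'}|+\Delta}{w}\, .
\end{equation}
\end{claim}
\begin{proof}
The first statement follows from~\eqref{eq:F_bounds}, as $\Delta\le w$. The second follows from Lemma~\ref{lemma:slopes}, since a single segment supplies $\mathcal O(1)$ slopes to an interval of length $\theta$. By Definition~\ref{def:arcs}, $\log|f''|$ is Lipschitz as a function of $f'$, with constant $\sup|f'''|/f''^2\le2/w$. Passing from $f$ to $F$ changes the slope by $\mathcal O(\Delta)$, and changes the logarithm of the second derivative by $\mathcal O(\Delta+\rho\ell^{-2})=\mathcal O(\Delta/w)$. This proves~\eqref{eq:lipschitz}.
\end{proof}

We apply Claim~\ref{claim:fourier} to each block. Translations do not affect $\sigma_r$ and $\kappa_r$, and the first two terms in the claim add up to $\mathcal O(R^{5/8})$. Take a smooth partition of unity in $q$, with one piece supported in $q\le2\la_0$ and the others of the form $\chi(q/\la)$. Here $\chi$ is supported in $[\frac12,2]$, and $\la\ge\la_0$ runs over a dyadic sequence. By Lemma~\ref{lemma:absolute} with $v=\theta$, the first piece contributes
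\begin{equation}\label{eq:low}
\lesssim R^\eps\big(\sqrt\rho+w\sqrt{\rho\la_0}+\theta^{-1}\big)\lesssim R^{5/8+\eps}\, .
\end{equation}

From now on we fix $k$ and $\la\ge\la_0$ with $k\la\le HR^\eps$. Write $Q_r(x)=y_r+\sigma_r(x-x_r)+\frac12\kappa_r(x-x_r)^2$. Completing the square, we have the Fresnel formula
\begin{multline*}
\int_{I_r}e\big(hQ_r(x)-ax\big)\,dx=\frac{\mathbf 1_{\{a/h\in Q_r'(I_r)\}}}{\sqrt{h\kappa_r}}\,e\Big(\frac18+hy_r-ax_r-\frac{(a-\sigma_rh)^2}{2\kappa_rh}\Big)\\
+\mathcal O\Big(\min\Big\{\sqrt{\frac\rho h},\ \frac{1}{h\operatorname{dist}(a/h,\partial Q_r'(I_r))}\Big\}\Big)\, .
\end{multline*}
Reduced fractions with $q\asymp\la$ are $\gtrsim\la^{-2}$ apart. We use the first bound in the minimum for the fractions nearest to the two endpoints, and the second for all others. With the factor $1/h$ included, the error terms add up to
\begin{equation}\label{eq:endpoints}
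\lesssim B\big(\sqrt\rho\,(k\la_0)^{-3/2}+k^{-2}\log R\big)\lesssim k^{-3/2}\big(R^{5/8}w^4\mu^3+\sqrt R\log R\big)\lesssim k^{-3/2}R^{5/8}\, .
\end{equation}
The main terms contribute $\mathcal O\big(\sqrt\rho\,(k\la)^{-3/2}\sum_r|S_r|\big)$, where
\[
S_r=\sum_{\substack{\gcd(p,q)=1\\ p/q\in Q_r'(I_r)}}W(q/\la)\,e\Big(\frac{k(p-\sigma_rq)^2}{2\kappa_rq}+kpx_r-kqy_r\Big)
\]
and $W(u)=u^{-3/2}\chi(u)\widehat\varphi(k\la u/H)$ has uniformly bounded derivatives.

\subsection{A lattice for each block}
Put
\[
n=\la^2\theta,\qquad T=\frac{k\la}{\mu},\qquad\beta_r=\frac{\la}{(2\rho\kappa_r)^{1/3}}\asymp\la\, .
\]
By~\eqref{eq:ranges}, we have
\begin{equation}\label{eq:nT}
1\lesssim n\lesssim T^2,\qquad R^{1/4}\lesssim T\le R,\qquad n^2/T=\la^3/(k\rho)\, .
\end{equation}
Define the lattice $\La_r=g_r\bZ^2\in\cL_n$ by
\[
g_r(p,q)=(\xi,\eta)=\Big(\frac{\beta_r}{n}(p-\sigma_rq),\ \frac q{\beta_r}\Big)\, .
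\]
In these coordinates, the phase in $S_r$ is $T\xi^2/\eta$ plus a linear function. The weight is supported where $\eta\asymp1$, and $\xi/\eta$ runs over a bounded interval. In~\eqref{eq:def_S} we take $C_3$ large, and $\omega=1$ on a sufficiently large compact subinterval of $(0,\infty)$. Let
\[
\cU=\Big\{\begin{pmatrix}u_1&u_2\\u_3&u_4\end{pmatrix}\in\SL_2(\bR):\ |u_2|\le1,\ \ |u_3|\le\frac1T,\ \ |u_4-1|\le\frac1T\Big\}\, .
\]
Its Haar measure is $|\cU|\asymp T^{-2}$.

\begin{claim}\label{claim:stable}
For all $u\in\cU$ we have $|S_r|\lesssim\cM(u\La_r)$.
\end{claim}
\begin{proof}
Let $(\xi',\eta')=u(\xi,\eta)$, so that $\xi=u_4\xi'-u_2\eta'$ and $\eta=u_1\eta'-u_3\xi'$. Since $u_1=1+\mathcal O(1/T)$, the function $T\xi^2/\eta-T(\xi'-u_2\eta')^2/\eta'$ has bounded derivatives in the relevant region. Also, $T(\xi'-u_2\eta')^2/\eta'$ differs from $T\xi'^2/\eta'$ by a linear function, and an interval for $\xi/\eta$ becomes an interval for $t=\xi'/\eta'$. Thus $S_r$ is a sum $S_V(u\La_r,z)$ with an additional weight, which is a uniformly smooth and compactly supported function of $(t,\eta')$. We remove its dependence on $\eta'$ by Fourier inversion, which only changes $z$, and its dependence on $t$ by partial summation.
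\end{proof}

Next we check that the neighborhoods $\cU\La_r$ do not overlap too much. Let $\cN$ be the number of triples $(r,r',\gamma)$ with $\gamma\in\SL_2(\bZ)$ and $g_{r'}\gamma g_r^{-1}\in\cU^{-1}\cU$.

\begin{lemma}\label{lemma:close}
We have $\cN\lesssim R^\eps(1+\mu)/\theta$.
\end{lemma}
\begin{proof}
Let $(c,d)$ be the bottom row of $\gamma$, and let $\gamma$ act on slopes as a M\"obius map. Matrices in $\cU^{-1}\cU$ satisfy the inequalities defining $\cU$ up to constant factors. Multiplying out $g_{r'}\gamma g_r^{-1}$, we obtain
\begin{equation}\label{eq:coincidence}
|c|\lesssim\frac1{T\theta}\lesssim R^{1/4}\mu,\qquad c\sigma_r+d=\frac{\beta_{r'}}{\beta_r}\big(1+\mathcal O(1/T)\big),\qquad|\gamma\sigma_r-\sigma_{r'}|\lesssim\theta\, .
\end{equation}
By Claim~\ref{claim:blocks}, each pair $(\gamma,r)$ allows $\mathcal O(R^\eps)$ values of $r'$.

For a given $c$ there are $\mathcal O(1+|c|w)$ possible matrices. Indeed, this bounds the number of choices for $d$. The bottom row determines $\gamma$ up to adding an integer to $\gamma\sigma$, and $\gamma\sigma_r$ is bounded. For $c=0$ this leaves $\mathcal O(1)$ choices. For $c\ne0$, the top left entry is $c\,\gamma\sigma_r+(c\sigma_r+d)^{-1}=\mathcal O(|c|)$ and is determined modulo $c$, so again there are $\mathcal O(1)$ choices. Hence, for any constant $C$, the matrices with $|c|\le C/w$ contribute $\mathcal O(R^\eps B/w)=\mathcal O(R^\eps/\theta)$.

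Now fix $\gamma$ with $|c|>C/w$, and take two solutions $(r,r')$ and $(s,s')$. Since $c\sigma_r+d$ and $c\sigma_s+d$ are $\asymp1$, we have $|\sigma_{r'}-\sigma_{s'}|\lesssim|\sigma_r-\sigma_s|+\theta$. Subtract the middle relations in~\eqref{eq:coincidence}, and use~\eqref{eq:lipschitz} together with $\theta,1/T\lesssim\Delta$. This gives
\[
|c|\,|\sigma_r-\sigma_s|\lesssim\frac{|\sigma_r-\sigma_s|+\Delta}{w}\, .
\]
If $C$ is large, it follows that $|\sigma_r-\sigma_s|\lesssim\Delta/(|c|w)$. By Claim~\ref{claim:blocks}, the remaining matrices therefore contribute
\[
\lesssim R^\eps\sum_{1\le c\lesssim R^{1/4}\mu}cw\Big(1+\frac{\Delta}{cw\theta}\Big)\lesssim R^\eps\Big(w\mu^2\sqrt R+\frac\mu\theta\Big)\lesssim R^\eps\,\frac{1+\mu}\theta\, ,
\]
where we used $w\mu\le1$ and $\mu\sqrt R=1/\theta$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:long}}
Push the Haar measure on $\cU$ forward to $\cL_n$ by each of the maps $u\mapsto u\La_r$, and let $\pi$ be the sum of the resulting densities. Then $\int\pi\asymp B|\cU|$. A relation $u\La_r=u'\La_{r'}$ means that $u'^{-1}u=g_{r'}\gamma g_r^{-1}$ for some $\gamma\in\SL_2(\bZ)$, and hence $\int\pi^2\lesssim\cN|\cU|$. By Claim~\ref{claim:stable} and H\"older's inequality,
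\[
\sum_r|S_r|\lesssim\frac1{|\cU|}\int\cM\,\pi\le\frac{\|\cM\|_{12}}{|\cU|}\Big(\int\pi\Big)^{5/6}\Big(\int\pi^2\Big)^{1/12}\lesssim B^{5/6}\cN^{1/12}T^{1/6}\|\cM\|_{12}\, .
\]
We insert Proposition~\ref{prop:moment} and Lemma~\ref{lemma:close}, along with
\[
B\lesssim\sqrt R\,w\mu,\qquad\theta^{-1}=\sqrt R\,\mu,\qquad T=k\la/\mu,\qquad n=\la^2/(\sqrt R\,\mu)\, .
\]
The outcome is
\[
\frac{\sqrt\rho}{(k\la)^{3/2}}\sum_r|S_r|\lesssim\frac{R^\eps}{k^{4/3}}\,w^{5/6}(1+\mu)^{1/12}\Big(\mu^{2/3}R^{2/3}\la^{-1/6}+\mu^{1/2}R^{1/2}\la^{1/3}\Big)\, .
\]
The factors involving $w$ and $\mu$ are bounded, because $w\lesssim\min(1,1/\mu)$. Since $R^{1/4}\lesssim\la\le R^{3/8+\eps}$, the right-hand side is $\mathcal O(k^{-4/3}R^{5/8+\eps})$. Sum this and~\eqref{eq:endpoints} over $k$ and over the $\mathcal O(\log R)$ values of $\la$. Together with~\eqref{eq:to_blocks} and~\eqref{eq:low}, this proves the proposition.
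\qed

\section{Completing the proofs}\label{sec:conclusion}

\subsection{Proof of Theorem~\ref{thm:plane}}
We first show that every simple arc $\Gamma$ satisfies
\begin{equation}\label{eq:all_arcs}
\cE(\Gamma)\lesssim R^{5/8+\eps}\, .
\end{equation}
This is trivial for arcs of length $\mathcal O(\ell)$. The functions $f''$ and $f'''$ are monotone and do not change sign, so each of the parts considered below is an arc.

The part where $|f''|>1/\ell$ has length at most $2\ell$. The part where $|f''|\le C_0\ell^{-2}$ consists of a flat arc, and of an arc with $|f'''|>\ell^{-3}$, whose length is at most $C_0\ell$. We divide the rest into dyadic ranges $1/\rho\le|f''|\le2/\rho$. In each range, the part where $|f'''|>1$ has length at most $1$, and the part where $|f'''|\le R^{-3}$ is $\rho$-curved. We divide what remains into dyadic ranges $s\le|f'''|\le2s$. On such a part $sL\le1/\rho$, so it is $\rho$-curved as well. There are $\mathcal O(\log^2R)$ parts, and~\eqref{eq:all_arcs} follows from Propositions~\ref{prop:short} and~\ref{prop:long}.

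By cylindrical decomposition~\cite[Ch.~2]{BCR98}, the set $E$ is a disjoint union of $\mathcal O_D(1)$ points, vertical segments, graphs of continuous semialgebraic functions, and open bands between two such graphs. Cut each graph at its non-analytic points and where its slope crosses $\pm1$, and regard the steep pieces as graphs over the $Y$-axis. Then cut again wherever one of the first four derivatives changes sign. All these conditions are semialgebraic of bounded complexity, so we get $\mathcal O_D(1)$ simple arcs and points. Vertical segments are simple arcs too.

The number of points of $\Psi(\bZ^2)$ on a simple arc is at most $2\cE(\Gamma)$. For a band, we apply Claim~\ref{claim:green} to its preimage under $\Psi$, which is a Jordan domain of the same area. Its boundary has $\mathcal O(R/\ell)$ segments, and $\sum\int|F''|\lesssim1$ by~\eqref{eq:F_bounds}. The theorem now follows from~\eqref{eq:all_arcs}.
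\qed

\subsection{Proof of Theorem~\ref{thm:sphere}}
For a cap $\mathcal C$, the set
\[
E=\big\{p:\ |p-p_0|<R/2,\ \ \Pi\big(4(p-p_0)/R\big)\in\mathcal C\big\}\subset[R,2R]^2
\]
is semialgebraic of bounded complexity, and its area is $N\operatorname{Area}(\mathcal C)/(4\pi)$. By Theorem~\ref{thm:plane}, the number of listed points in $\mathcal C$ differs from this area by $\mathcal O(N^{5/16+\eps})$. The case $\mathcal C=\bS^2$ shows that truncating or padding affects $\mathcal O(N^{5/16+\eps})$ points. Dividing by $N$, we obtain the theorem.
\qed

\appendix
\section{The twelfth moment: Proof of Proposition~\ref{prop:moment}}\label{sec:moment}
We use decoupling for the twisted cubic~\cite[Theorem~1.2]{BDG16}, in its standard formulation by Fourier supports (see also~\cite{GLYZ21}). Divide the curve $\{(t,t^2,t^3):0\le t\le1\}$ into $K$ arcs over intervals of length $1/K$. If $f_i$ is a Schwartz function with Fourier support in the $CK^{-3}$-neighborhood of the $i$-th arc, then
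\begin{equation}\label{eq:BDG}
\Big\|\sum_if_i\Big\|_{L^{12}(\bR^3)}\lesssim_{C,\eps}K^\eps\Big(\sum_i\|f_i\|_{L^{12}(\bR^3)}^2\Big)^{1/2}\, .
\end{equation}

We may assume that $T$ is large, and we put $K=\lceil T^\eps\rceil$. A partition of unity costs a factor $\mathcal O(K^3)$ and lets us assume that $\omega$ is supported within $K^{-3}$ of a point $\eta_0\asymp1$, with $|\omega|\lesssim1$ and $|\omega'|\lesssim K^3$. We write $\|\cdot\|$ for the $L^{12}$ norm over pairs $(\La,z)$, where $\La\in\cL_n$, and $z$ is uniform in $\bR^2/\La^*$, with $\La^*$ the dual lattice. This probability measure is invariant under translations of $z$, and under $(\La,z)\mapsto(g\La,g^{-\mathsf T}z)$ for $g\in\SL_2(\bR)$.

The shear $\xi\mapsto\xi-t_0\eta$ changes the phase by a linear function, and the dilation $\xi\mapsto\xi/s$ replaces $(n,T)$ by $(ns,Ts^2)$. Thus, a sum over an interval of length $s$ is the same as a sum over the unit interval with parameters $(ns,Ts^2)$. We refer to this as \emph{rescaling}. Finally, two non-proportional vectors of $\La$ have determinant at least $1/n$ in absolute value. Therefore
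\begin{equation}\label{eq:count}
\#\big\{(\xi,\eta)\in\La\text{ primitive}:\ \eta\asymp1,\ \xi/\eta\in V\big\}\lesssim1+n|V|\, .
\end{equation}
We will decouple down to the scale $s_0$, where the sums have size at most about $Z$:
\[
s_0=\max\big\{1/n,\ (n/T^2)^{1/3}\big\}\lesssim1,\qquad Z=1+n/\sqrt T\, .
\]

\begin{claim}\label{claim:base}
If $|V|\lesssim s_0$, then $|S_V(\La,z)|\lesssim T^\eps Z$ for all $\La$ and $z$.
\end{claim}
\begin{proof}
If $T\ge n^2$, then $s_0=1/n$ and we use~\eqref{eq:count}. Otherwise, rescale an interval of length $s_0$. This leaves $n/\sqrt T$ unchanged and reduces us to the case $n=T^2\ge1$, with $V$ a bounded interval.

Let $\mathbf v$ be a shortest vector of $\La$, so that $|\mathbf v|\lesssim n^{-1/2}$, and complete it to a basis $\mathbf v,\mathbf v'$. The sum runs over vectors $i\mathbf v+j\mathbf v'$ with $\gcd(i,j)=1$ and $|j|\lesssim n|\mathbf v|$. The line $j=0$ contributes $\mathcal O(1)$. For fixed $j\ne0$, the variable $i$ runs over an interval of length $\mathcal O(1/|\mathbf v|)$, the weight has bounded variation, and the second derivative of the phase in $i$ is $2Tj^2/(n^2\eta^3)$. Remove the coprimality condition by M\"obius inversion. For each divisor of $j$, the second derivative test for sums~\cite[Theorem~5.9]{Tit86} gives the bound
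\[
\mathcal O\Big(\frac{\sqrt T\,|j|}{n|\mathbf v|}+\frac{n}{\sqrt T\,|j|}+1\Big)\, .
\]
Summing over $j$ and its divisors, we get $\mathcal O\big(n^\eps(\sqrt{nT}+n/\sqrt T)\big)=\mathcal O(n^{\eps}\cdot n/\sqrt T)$.
\end{proof}

\begin{claim}\label{claim:step}
Let $V$ be a half-open interval of length $s\in[K^4s_0,1]$, divided into $K$ equal intervals $V_i$. Then
\[
\|S_V\|\lesssim K^\eps\Big(\sum_i\|S_{V_i}\|^2\Big)^{1/2}+K^8Z\, .
\]
\end{claim}
\begin{proof}
Rescale to $V=[0,1)$. The new parameters $n'=ns$ and $T'=Ts^2$ satisfy $n'\ge1$, $T'\ge K^8$ and $n'/T'\le Z$. For $\zeta\in\bR^3$, let $E_i(\zeta)$ be the sum $S_{V_i}(\La,z)$ with each term multiplied by
\[
e\big(\eta(\zeta_1t+\zeta_2t^2+\zeta_3t^3)\big),\qquad t=\xi/\eta\, ,
\]
and let $E=\sum_iE_i$. The frequencies of $E_i$ lie within $\mathcal O(K^{-3})$ of the $i$-th arc of the twisted cubic dilated by $\eta_0$. Take a Schwartz function $\phi$ with compact Fourier support and with $|\phi|\ge1$ on the unit ball. Applying~\eqref{eq:BDG} to $E_i(\zeta)\phi(\zeta/K^3)$, integrating over $(\La,z)$ and using Minkowski's inequality, we obtain
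\begin{equation}\label{eq:decoupled}
\Big(\int_{|\zeta|\le K^3}\|E(\zeta)\|^{12}\,d\zeta\Big)^{1/6}\lesssim K^{2\eps}\sum_i\Big(\int\|E_i(\zeta)\|^{12}\,|\phi(\zeta/K^3)|^{12}\,d\zeta\Big)^{1/6}\, .
\end{equation}
The region $|\zeta|>K^4$ is negligible, since $|E_i|$ is bounded by a fixed power of $K$.

For $|\zeta|\le K^4$, the extra phase can be produced by moving the lattice. Define $g\in\SL_2(\bR)$ by
\[
g(\xi,\eta)=(\xi',\eta')=\Big(\exp\big(\tfrac{\zeta_2}{3T'}\big)\,\xi,\ \exp\big(-\tfrac{\zeta_2}{3T'}\big)\big(\eta-\tfrac{\zeta_3}{T'}\xi\big)\Big)\, .
\]
Both $\eta$ and $t$ change by $\mathcal O(K^4/T')$, and
\[
T'\xi'^2/\eta'=T'\xi^2/\eta+\eta(\zeta_2t^2+\zeta_3t^3)+\mathcal O(K^8/T')\, .
\]
By~\eqref{eq:count}, there are $\mathcal O(n')$ terms, of which $\mathcal O(1+n'K^4/T')$ cross an endpoint of the interval. Hence
\[
E_i(\zeta)=S_{V_i}\big(g\La,\ g^{-\mathsf T}(z+(\zeta_1,0))\big)+\mathcal O(1+K^8n'/T')\, .
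\]
By invariance, $\|E_i(\zeta)\|=\|S_{V_i}\|+\mathcal O(1+K^8n'/T')$, and the same holds for $E$ and $S_V$. For the $E_i$ the error is in fact $\mathcal O(K^7Z)$, because each has only $\mathcal O(1+n'/K)$ terms. Inserting these relations in~\eqref{eq:decoupled} proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:moment}]
Let $V$ have length $s\in[s_0,1]$. We iterate Claim~\ref{claim:step} until the intervals are shorter than $K^4s_0$, which takes $\mathcal O(1/\eps)$ steps. We then cut them into $\mathcal O(K^4)$ parts and use Claim~\ref{claim:base}. This gives
\begin{equation}\label{eq:fixed_V}
\|S_V\|\lesssim T^{\mathcal O(\eps)}Z\,(s/s_0)^{1/2}\, .
\end{equation}

Next we take the supremum in $z$. If $S_V(\La,\cdot)$ has two or more terms, then $\La$ contains two independent vectors of bounded length, and so has $\mathcal O(n)$ points in any fixed ball. In that case $S_V^6$ has $\mathcal O(n)$ frequencies. By the Cauchy--Schwarz inequality and Parseval's identity, for every $\La$,
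\[
\sup_z|S_V(\La,z)|^{12}\lesssim1+n\int_{\bR^2/\La^*}|S_V(\La,z)|^{12}\,dz\, ,
\]
where $dz$ has total mass one.

Finally, every interval in $[-C_3,C_3]$ is a disjoint union of $\mathcal O(\log T)$ dyadic intervals with lengths in $[s_0,1]$, and at most two intervals of length $\mathcal O(s_0)$. The latter are covered by Claim~\ref{claim:base}. There are $\mathcal O(1/s)$ dyadic intervals of length $s$, so~\eqref{eq:fixed_V} gives
\[
\|\cM\|_{L^{12}(\cL_n)}^{12}\lesssim T^{\mathcal O(\eps)}Z^{12}\Big(1+n\sum_{\substack{s_0\le s\le1\\ s\text{ dyadic}}}\frac1s\Big(\frac s{s_0}\Big)^6\Big)\lesssim T^{\mathcal O(\eps)}\,n\,\big(Zs_0^{-1/2}\big)^{12}\, .
\]
Since $Zs_0^{-1/2}\asymp\sqrt n\,(1+n^2/T)^{1/6}$, the proposition follows.
\end{proof}

\end{document}
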